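\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\CC{{\mathbb C}}
\newcommand\NN{{\mathbb N}}
\newcommand\GA{{\mathcal A}}
\newcommand\GX{{\mathcal X}}
\newcommand\GP{{\mathcal P}}
\newcommand\GQ{{\mathcal Q}}
\newcommand\Sep{{\mathfrak S}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fd{{\mathfrak d}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\title{Estimates near the origin and the undecidability of automatic continuity on commutative semiprime Banach algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that it is consistent with ZFC that the separating ideal of every derivation on a commutative Banach algebra, and of every epimorphism between such algebras, is nilpotent. In particular, it is consistent that every commutative semiprime Banach algebra has a unique complete norm and only continuous derivations. The proof rests on an estimate near the origin for a possibly discontinuous functional calculus on a radical algebra with a dense principal ideal, such as the algebra of a quasinilpotent analytic semigroup. An example shows that these conclusions fail under the continuum hypothesis, so they are independent of ZFC.
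\end{abstract}

\section{Introduction}

Our aim is to settle the status of three assertions which have been studied in automatic continuity theory since the 1970s. All algebras in this paper are complex and commutative, and an algebra is {\em semiprime} if it has no nonzero nilpotent element.
\begin{itemize}
\item[(A)] Every derivation on a semiprime Banach algebra is continuous.
\item[(B)] Any two complete algebra norms on a semiprime algebra are equivalent.
\item[(C)] The separating ideal of every derivation on a Banach algebra, and of every epimorphism between Banach algebras, is nilpotent.
\end{itemize}
The books \cite{dales,sinclair} are the standard references for these questions. By the closed graph theorem, (C) implies (A) and (B).

For semisimple algebras, (B) goes back to Gelfand and (A) is a theorem of Johnson \cite{johnson}. Thomas \cite{thomas} showed that every derivation on a Banach algebra maps into the radical; see \cite{runde} for reductions and special cases of (A). The obstruction to a general proof was identified by Cusack \cite{cusack}.

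\begin{thm}\label{thm:cusack}
If {\rm (C)} is false, then there is a radical Banach algebra $R\ne\{0\}$ such that $aR$ is dense in $R$ for every nonzero $a\in R$.
\end{thm}

The natural route to (C) therefore led through the closed ideal problem. Esterle's work on that problem \cite{esterle83} is also the origin of the lower estimates for semigroups obtained by Chalendar, Esterle and Partington \cite{CEP1,CEP2}; the history is told in \cite{esterle19}. The algebra of a quasinilpotent analytic semigroup is a radical algebra with a dense principal ideal, and its study in \cite[Sec.~4]{CEP2} starts from two facts: a difference of two values of the functional calculus is divisible by the difference of the arguments, and the resolvent cannot be bounded, by Liouville's theorem.

We use the same two facts for a functional calculus that is not assumed to be continuous, and in this way we prove (C) without looking for closed ideals. The regularity that is missing is supplied by the following axiom.
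\begin{itemize}
\item[(S)] For every function $f:2^\NN\to2^\NN$ there is a non-meagre set $L\subset 2^\NN$ such that the restriction $f|_L$ is continuous.
\end{itemize}
Shelah \cite[Thm.~1.4]{shelah} proved that (S) is consistent with ZFC, if ZFC is consistent. No knowledge of forcing is needed below.

In Section~\ref{sec:2} we attach a functional calculus to each derivation, epimorphism or module homomorphism.

Section~\ref{sec:3} contains the main results. Assuming (S), we estimate the coefficients of such a calculus at the origin (Theorem~\ref{thm:estimate}), and deduce (A), (B) and (C) with no separability assumption (Theorem~\ref{thm:main}). The consequences for analytic semigroups are given in Corollary~\ref{cor:semigroup}.

Section~\ref{sec:4} shows that an additional axiom cannot be avoided, since (A), (B) and (C) all fail under the continuum hypothesis (CH). Thus each of them is independent of ZFC (Corollary~\ref{cor:indep}), as is the continuity of homomorphisms from $C[0,1]$, by the work of Dales, Esterle, Solovay and Woodin (see \cite{DW}). Proofs of (A) and (C) in ZFC are claimed in the preprint \cite{garimella}; that claim is incompatible with Section~\ref{sec:4}.

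\section{Separating spaces and functional calculus}
\label{sec:2}

We write $A^\#$ for the algebra $A$ with an identity adjoined. A derivation from $A$ into an $A$-module is a linear map with $D(ab)=aDb+bDa$, and an epimorphism is a surjective homomorphism. The {\em separating space} of a linear map $\psi:E\to\GX$ between Banach spaces is
\[
\Sep(\psi)=\{y\in\GX:\ \psi(\xi_n)\to y\hbox{ for some sequence }\xi_n\to0\}.
\]
It is closed, and it is an ideal when $\psi$ is an epimorphism or a derivation on an algebra. If $W$ is a bounded operator on $\GX$, then $W\psi$ is continuous if and only if $W\Sep(\psi)=\{0\}$. We need the following case of the stability lemma \cite[Lem.~1.6]{sinclair}.

\begin{lem}\label{lem:stab}
If $U$ and $W$ are bounded operators on $E$ and $\GX$ such that $\psi U-W\psi$ is continuous, then the sequence $\overline{W^n\Sep(\psi)}$ is eventually constant.
\end{lem}

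Let $\GX$ be a Banach module over a Banach algebra $A$. We say that a function $F:A\to\GX$ {\em preserves congruences} if
\begin{equation}\label{eq:cong}
F(\lambda)-F(\mu)\in(\lambda-\mu)\GX\qquad(\lambda,\mu\in A),
\end{equation}
and that it has the {\em coefficients} $b_0,b_1,\ldots\in\GX$ at the origin if
\begin{equation}\label{eq:taylor}
F(\lambda)-\sum_{k=0}^n\lambda^kb_k\in\lambda^{n+1}\GX\qquad(\lambda\in A,\ n\ge0).
\end{equation}
Both conditions are purely algebraic.

\begin{lem}\label{lem:calculus}
Let $A$ be a Banach algebra, and let $\psi:E\to\GX$ be one of the following:

(i) a module homomorphism between Banach $A$-modules;

(ii) an epimorphism from a Banach algebra $E$ onto $\GX=A$;

(iii) a derivation from $E=A$ into a Banach $A$-module.

\noindent If $\xi_n\in E$ and $\|\xi_n\|\le1/n!$ for $n\ge0$, then there is a function $F:A\to\GX$ which preserves congruences and has the coefficients $\psi(\xi_n)$ at the origin.
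\end{lem}

\begin{proof}
Put $f(\lambda)=\sum_{k\ge0}\lambda^k\xi_k$, where $\lambda\in A$ in cases (i) and (iii), and $\lambda\in E$ in case (ii). Then
\[
f(\lambda)-f(\mu)=(\lambda-\mu)f[\lambda,\mu],\qquad f(\lambda)=\sum_{k=0}^n\lambda^k\xi_k+\lambda^{n+1}f_n(\lambda),
\]
where the series $f[\lambda,\mu]=\sum_{i,j\ge0}\lambda^i\mu^j\xi_{i+j+1}$ and $f_n(\lambda)=\sum_{k\ge0}\lambda^k\xi_{n+1+k}$ converge absolutely in $E$. In case (i) we take $F=\psi\circ f$. In case (ii) we choose a preimage $\hat\lambda$ of each $\lambda\in A$, and take $F(\lambda)=\psi(f(\hat\lambda))$.

In case (iii) we take $F(\lambda)=\psi(f(\lambda))-f'(\lambda)\psi(\lambda)$, where $f'$ is the termwise derivative. Then
\begin{align*}
F(\lambda)-F(\mu)={}&(\lambda-\mu)\psi(f[\lambda,\mu])\\
&+(f[\lambda,\mu]-f'(\lambda))\psi(\lambda)-(f[\lambda,\mu]-f'(\mu))\psi(\mu).
\end{align*}
Termwise division shows that $f[\lambda,\mu]-f'(\lambda)$ and $f[\lambda,\mu]-f'(\mu)$ belong to $(\lambda-\mu)A$, so \eqref{eq:cong} holds. The left side of \eqref{eq:taylor}, with $b_k=\psi(\xi_k)$, is $\lambda^{n+1}\big(\psi(f_n(\lambda))-f_n'(\lambda)\psi(\lambda)\big)$.
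\end{proof}

A discontinuous $\psi$ thus provides a way of summing rapidly divergent power series. Allan \cite{allan} showed that all formal power series can be evaluated, homomorphically, at a single quasinilpotent element $t\ne0$ with $t\in\overline{t^2A}$. We shall see that under (S) the presence of such an element forbids a summation which is coherent, in the sense of \eqref{eq:cong}, over the whole algebra.

\section{The case of Shelah's axiom}
\label{sec:3}

In the first two subsections $R\ne\{0\}$ is a separable radical Banach algebra, and $t\in R$ is such that $tR$ is dense in $R$. For $g\in R$ the resolvent $(\zeta-g)^{-1}=\sum_{k\ge0}\zeta^{-k-1}g^k\in R^\#$ is holomorphic on $\CC\setminus\{0\}$, and for all $\rho>0$
\begin{equation}\label{eq:residue}
\frac1{2\pi i}\int_{|\zeta|=\rho}(\zeta-g)^{-j}\,d\zeta=
\begin{cases}1&\hbox{if }j=1,\\0&\hbox{if }j\ge2.\end{cases}
\end{equation}
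The dual space $Y=R^*$ is an $R^\#$-module, with $\langle ay,c\rangle=\langle y,ac\rangle$. Its closed ball $Y_N$ of radius $N$ is weak$^*$ compact and metrizable. We put $\Omega=\{v\in R:\overline{vR}=R\}$.

\subsection{Preliminary results}

We first put (S) into the form in which it will be used. The facts on Polish spaces quoted in this section can be found in \cite{kechris}.

\begin{lem}\label{lem:S}
Assume {\rm (S)}. Every function $F:R\to Y$ has a bounded, weak$^*$ continuous restriction to some non-meagre subset of $R$.
\end{lem}

\begin{proof}
Let $(c_j)$ be dense in $R$, define $f:R\to\CC^\NN$ by $f(\lambda)=(\langle F(\lambda),c_j\rangle)_j$, and let $J:\CC^\NN\to2^\NN$ be a Borel isomorphism. The perfect Polish spaces $R$ and $2^\NN$ have homeomorphic dense $G_\delta$ subsets, so by (S) the restriction of $J\circ f$ to some non-meagre set is continuous. This restriction extends continuously to a $G_\delta$ set, and hence to a Borel map on $R$. Thus $f$ agrees with a Borel map on a non-meagre set. A Borel map has a continuous restriction to a comeagre set, so $f|_L$ is continuous for some non-meagre $L$. Finally, $L\cap F^{-1}(Y_M)$ is non-meagre for some $M$, and this set has the required properties.
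\end{proof}

\begin{lem}\label{lem:basic}
(i) The set $\Omega$ is dense in $R$.

(ii) If $a_k\to a$ in $R$, $y_k\in a_kY_N$ and $y_k\to y$ weak$^*$, then $y\in aY_N$.

(iii) If $y\in aY_N$ for every $a$ in a nonempty open subset of $R$, then $y=0$.
\end{lem}

\begin{proof}
For $g\in R$ and $\zeta\ne0$ we have $t(\zeta-g)R=tR$, so $t(\zeta-g)\in\Omega$. Letting $\zeta\to0$ gives (i). Part (ii) follows from the compactness of $Y_N$.

For (iii), choose $g\in R$ such that $-tg$ lies in the open set. Then $y\in t(\zeta-g)Y_N$, and so $\|(\zeta-g)^{-1}y\|\le N\|t\|$, for all small $\zeta\ne0$. By \eqref{eq:residue}, $\|y\|\le\rho N\|t\|$ for all small $\rho>0$.
\end{proof}

A bound on ordinary difference quotients only makes a function Lipschitz. The next lemma shows that a quasinilpotent term in the denominator makes it holomorphic.

\begin{lem}\label{lem:holo}
Let $g\in\Omega$, and let $f_1,f_2$ be bounded weak$^*$ continuous functions from the disc $D(0,2r)$ to $Y$. If
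\[
\sup_{z\ne w}\big\|(w-z-g)^{-1}(f_2(w)-f_1(z))\big\|<\infty,
\]
then $f_2$ is holomorphic on $D(0,r)$.
\end{lem}

\begin{proof}
Let $m$ be area measure, and let $\eta$ be a smooth radial function of integral $1$ supported in $\{1<|\zeta|<2\}$. For $0<\rho<r/2$ put $k_\rho(\zeta)=\zeta^2\rho^{-2}\eta(\zeta/\rho)$. Then $\int(|k_\rho|+|\bar\partial k_\rho|)\,dm=O(\rho)$. Also
\begin{equation}\label{eq:kernel}
\int k_\rho(\zeta)(\zeta-g)^{-1}\,dm(\zeta)=g,\qquad \int\bar\partial k_\rho(\zeta)(\zeta-g)^{-1}\,dm(\zeta)=0,
\end{equation}
by expansion of the resolvent and by integration by parts, respectively. For $\chi\in C_c^\infty(D(0,r))$ consider the weak$^*$ integral
\[
I_\rho=\iint\bar\partial_w\big[\chi(w)k_\rho(w-z)\big]\,(w-z-g)^{-1}(f_2(w)-f_1(z))\,dm(w)\,dm(z).
\]
By hypothesis $\|I_\rho\|=O(\rho)$.

The term containing $f_1(z)$ vanishes on integration in $w$, because the resolvent is holomorphic near the support of the kernel. In the term containing $f_2(w)$ we integrate first in $z$ and use \eqref{eq:kernel}. This gives
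\[
I_\rho=g\int\bar\partial\chi(w)f_2(w)\,dm(w),
\]
which does not depend on $\rho$ and is therefore zero. Since $gR$ is dense, $g$ acts injectively on $Y$. Hence $\int\bar\partial\chi\,\langle f_2,c\rangle\,dm=0$ for all $\chi$ and all $c\in R$. By Weyl's lemma each $\langle f_2,c\rangle$ is holomorphic, and so is the bounded function $f_2$.
\end{proof}

\subsection{Estimates near the origin}

\begin{thm}\label{thm:estimate}
Assume {\rm (S)}. Let $\GX$ be a Banach $R$-module, and suppose that $F:R\to\GX$ preserves congruences and has the coefficients $(b_n)$ at the origin. Then
\[
\limsup_{n\to\infty}\|t^{n+1}b_n\|^{1/n}<\infty.
\]
\end{thm}

\begin{proof}
It is enough to prove that
\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\|t^nb_n\|^{1/n}<\infty\qquad\hbox{when }\GX=Y.
\end{equation}
Indeed, in the general case each $\phi\in\GX^*$ gives a module homomorphism $\iota:\GX\to Y$, with $\langle\iota y,c\rangle=\phi(cy)$. Applying \eqref{eq:goal} to $\iota\circ F$ and evaluating at $t$, we find an integer $C$ such that $|\phi(t^{n+1}b_n)|\le C^{n+1}$ for all $n$. By Baire's theorem one $C$ serves for all $\phi$ in some ball, and the result follows. We now prove \eqref{eq:goal} in four steps.

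\medskip
1) {\em A uniform form of \eqref{eq:cong}.} By Lemma~\ref{lem:S} there is a non-meagre set $L$ such that $F|_L$ is weak$^*$ continuous, with values in some $Y_M$. There is a nonempty open set $O$ such that $L$ meets every nonempty open subset of $O$ in a non-meagre set, and we replace $L$ by $L\cap O$. The sets
\[
K_N=\{(\lambda,\mu)\in L\times L:\ F(\lambda)-F(\mu)\in(\lambda-\mu)Y_N\}\qquad(N\in\NN)
\]
cover $L\times L$, and they are relatively closed in $L\times L$ by Lemma~\ref{lem:basic}(ii). By the Kuratowski--Ulam theorem $L\times L$ is non-meagre. Hence some $K_N$ is dense in a product $U\times U'$ of nonempty open subsets of $O$, and then
\begin{equation}\label{eq:rect}
(L\cap U)\times(L\cap U')\subset K_N.
\end{equation}

2) {\em Continuous extension.} For $\lambda\in O$ let $\Sigma(\lambda)\subset Y_M$ be the set of weak$^*$ limits of sequences $F(\lambda_k)$ with $\lambda_k\in L$ and $\lambda_k\to\lambda$. It is nonempty, by compactness. By \eqref{eq:rect} and Lemma~\ref{lem:basic}(ii),
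\[
\Sigma(\lambda)-\Sigma(\mu)\subset(\lambda-\mu)Y_N\qquad(\lambda\in U,\ \mu\in U').
\]
So if $\lambda\in U$ and $y,y'\in\Sigma(\lambda)$, then $y-y'\in(\lambda-\mu)Y_{2N}$ for all $\mu\in U'$, and $y=y'$ by Lemma~\ref{lem:basic}(iii). The same holds at points of $U'$. Thus $F|_L$ has a weak$^*$ limit $\Phi(\lambda)$ at every $\lambda\in U\cup U'$. The function $\Phi:U\cup U'\to Y_M$ is weak$^*$ continuous, it agrees with $F$ at points of $L$, and
\begin{equation}\label{eq:Phi}
\Phi(\lambda)-\Phi(\mu)\in(\lambda-\mu)Y_N\qquad(\lambda\in U,\ \mu\in U').
\end{equation}

3) {\em Holomorphy.} Let $\mu\in U'$ and $v\in\Omega$. The set of $g\in R$ with $\mu+vg\in U$ is open and nonempty, so it contains some $g\in\Omega$. For small $z,w\in\CC$ put
\[
f_1(z)=\Phi(\mu+vg+zv),\qquad f_2(w)=\Phi(\mu+wv).
\]
By \eqref{eq:Phi} we have $f_2(w)-f_1(z)\in(w-z-g)vY_N$, so $f_2$ is holomorphic near $0$ by Lemma~\ref{lem:holo}. As $\mu$ was arbitrary, $w\mapsto\Phi(\mu+wv)$ is holomorphic wherever $\mu+wv\in U'$. The same is true for every $v\in R$, because $\Omega$ is dense and bounded pointwise limits of holomorphic functions are holomorphic.

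\medskip
4) {\em Cauchy's formula for the coefficients.} Choose an open ball $U''$ and $r>0$ such that $U''+wt\subset U'$ for $|w|\le r$. The set $G=\{g\in R:-tg\in U''\}$ is nonempty, open and convex. For $g\in G$ and $n\ge0$ define
\[
I_n(g)=\frac1{2\pi i}\int_{|w|=r}(w-g)^{-n-1}\,\Phi(t(w-g))\,dw.
\]
By step 3 the radius $r$ may be replaced by any $\rho\in(0,r)$, and $I_n$ is holomorphic on the intersection of $G$ with each complex line.

Fix $n$. Since $L\cap U''$ is non-meagre, \eqref{eq:taylor} gives an integer $N'$ such that
\begin{equation}\label{eq:local}
\Phi(\lambda)-\sum_{k=0}^n\lambda^kb_k\in\lambda^{n+1}Y_{N'}
\end{equation}
on a dense subset of some nonempty open set $U_n\subset U''$. By Lemma~\ref{lem:basic}(ii), \eqref{eq:local} holds throughout $U_n$. If $-tg\in U_n$, we may use it with $\lambda=t(w-g)$ on a small circle $|w|=\rho$, and \eqref{eq:residue} gives
\[
\|I_n(g)-t^nb_n\|\le\rho N'\|t^{n+1}\|.
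\]
Thus $I_n=t^nb_n$ on a nonempty open subset of $G$. By the identity theorem, applied on complex lines, $I_n=t^nb_n$ on all of $G$. We may therefore use one point $g_0\in G$ for every $n$, and we obtain
\[
\|t^nb_n\|=\|I_n(g_0)\|\le rM\max_{|w|=r}\|(w-g_0)^{-1}\|^{n+1}.
\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Automatic continuity}

\begin{thm}\label{thm:kill}
Assume {\rm (S)}. Let $A$ be a Banach algebra, and let $t\in A$ be a quasinilpotent element with $t\in\overline{t^2A}$. Then $t\,\Sep(\psi)=\{0\}$ for every map $\psi$ of one of the three types in Lemma~\ref{lem:calculus}.
\end{thm}

\begin{proof}
Suppose that $ty\ne0$ for some $y\in\Sep(\psi)$. For each $n$ we have $t\in\overline{t^{n+1}A}$, so $t^{n+1}y\ne0$, and the map $\xi\mapsto t^{n+1}\psi(\xi)$ is unbounded. Choose $\xi_n$ with
\[
\|\xi_n\|\le1/n!,\qquad\|t^{n+1}\psi(\xi_n)\|\ge n!,
\]
and let $F$ be given by Lemma~\ref{lem:calculus}.

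Take $c_k\in A$ with $t^2c_k\to t$, let $A_0$ be the closed unital subalgebra of $A^\#$ generated by $t$ and the $c_k$, and put $R=\overline{tA_0}$. Then $R$ is a separable radical subalgebra of $A$ containing $t$, and $\overline{tR}=\overline{t^2A_0}=R$. The restriction of $F$ to $R$ contradicts Theorem~\ref{thm:estimate}.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Assume {\rm (S)}. Let $A$ be a commutative Banach algebra, and let $\psi$ be a derivation on $A$, or an epimorphism from a commutative Banach algebra onto $A$. Then $\Sep(\psi)$ is nilpotent. In particular, if $A$ is semiprime, then $\psi$ is continuous, and all complete algebra norms on $A$ are equivalent.
\end{thm}

\begin{proof}
The ideal $\Sep=\Sep(\psi)$ lies in the radical of $A$. For a derivation this follows from Thomas's theorem \cite{thomas}. For an epimorphism it holds because $\chi\circ\psi$ is a character, and hence continuous, for every character $\chi$ of $A$.

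Let $s\in\Sep$. We apply Lemma~\ref{lem:stab}, taking for $W$ multiplication by $s$, and for $U$ multiplication by $s$ or by a preimage of $s$, as appropriate. This gives $m\ge1$ with $\overline{s^m\Sep}=\overline{s^{2m+2}\Sep}$. The quasinilpotent element $t=s^{m+1}$ therefore satisfies
\[
t\in s^m\Sep\subset\overline{t^2A}.
\]
By Theorem~\ref{thm:kill}, $s^{m+2}=ts=0$. So every element of the Banach algebra $\Sep$ is nilpotent, and such a Banach algebra is nilpotent \cite{grabiner}.

If $A$ is semiprime, then $\Sep=\{0\}$. The last assertion follows on taking for $\psi$ the identity map between two complete algebra norms.
\end{proof}

The algebras considered in \cite[Sec.~4]{CEP2} need not be semiprime, but Theorem~\ref{thm:kill} applies to them directly. For the Volterra algebra, the continuity of module derivations was proved in ZFC by Jewell \cite{jewell}, using its lattice of closed ideals.

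\begin{cor}\label{cor:semigroup}
Assume {\rm (S)}. Let $(T(z))_{|\arg z|<\alpha}$ be a bounded analytic semigroup of quasinilpotent operators on a Banach space $\GX$, and let $\GA_T$ be the closed algebra that it generates. Then $\GA_T$ has a unique complete norm, and every derivation from $\GA_T$ into a Banach module is continuous. If $T(1/n)\to I$ strongly, then every linear map on $\GX$ commuting with $\GA_T$ is bounded.
\end{cor}

\begin{proof}
Let $t=T(1)$. A continuous functional which vanishes on $t^2\GA_T$ vanishes at $T(z)$ for $z>2$, and hence for all $z$. So $t^2\GA_T$ is dense, and Theorem~\ref{thm:kill} gives $\GA_T\Sep(\psi)=\{0\}$ for each of the maps $\psi$ concerned. Since $(T(1/n))$ is a bounded approximate identity for $\GA_T$, the first and last assertions follow.

For a derivation $D$ we have shown that $\xi\mapsto aD\xi$ is continuous for each $a\in\GA_T$. By Cohen's factorization theorem (see \cite{dales}), every null sequence in $\GA_T$ has the form $(a\eta_n)$ with $\eta_n\to0$. Then $D(a\eta_n)=aD\eta_n+\eta_nDa\to0$.
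\end{proof}

\section{The case of the continuum hypothesis}
\label{sec:4}

In this section we show that (S) cannot be omitted from Theorem~\ref{thm:main}. In view of Theorem~\ref{thm:cusack} we need an algebra without nontrivial closed ideals, and we construct one, in ZFC, which has many bounded derivations. The plan of making a whole ball of elements approximately cyclic at a large uniform cost, and of using product inequalities to protect the norm, comes from Enflo's work on invariant subspaces \cite{enflo}.

\subsection{Preliminary results}

For a polynomial $f$, let $|f|$ be the sum of the moduli of its coefficients. The following inequality is due to Enflo \cite{enflo}; see also \cite{BBEM}. The usual statement is for homogeneous polynomials, and the general case follows by homogenization.

\begin{thm}\label{thm:enflo}
For each $d$ there is a $c_d>0$ such that $|fg|\ge c_d|f||g|$ for all complex polynomials $f,g$ of degree at most $d$, in any number of variables.
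\end{thm}

Let $V$ be a countable set of {\em letters}, and let $\GP$ be the polynomial algebra in the variables $x$ and $v^{(\gamma)}$. Here $v\in V$, $\gamma=(\gamma_1,\gamma_2,\ldots)$ is a finitely supported sequence of non-negative integers, and $v^{(0)}=v$. Define commuting derivations $\partial_1,\partial_2,\ldots$ on $\GP$ by $\partial_ix=0$ and $\partial^\gamma v=v^{(\gamma)}$. We put $|\gamma|=\sum i\gamma_i$, and grade $\GP$ by $\deg x=1$ and $\deg v^{(\gamma)}=1+|\gamma|$. If $f_j$ is the component of $f$ of degree $j$, set
\[
|f|_{d,\rho}=\sum_{j\le d}\rho^j|f_j|,\qquad|f|_d=|f|_{d,1}\qquad(d\ge1,\ \rho>0).
\]
These seminorms are submultiplicative. Since $\partial_i$ raises degrees by $i$ and $|\partial_if_j|\le j|f_j|$, it is a contraction for $|\cdot|_{d,\rho}$ when $\rho\le1/d$.

Convergence, closure and boundedness in $\GP$ refer to the seminorms $|\cdot|_d$. A set is {\em separated} if $0$ is not in its closure, that is, if some $|\cdot|_d$ has a positive lower bound on it.

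A {\em substitution} is a unital endomorphism of $\GP$ which fixes $x$ and commutes with every $\partial_i$. Its values on the letters may be prescribed freely. If they form a bounded set and have no constant terms, then the substitution is continuous: it does not lower degrees, and a monomial of degree at most $d$ has at most $d$ factors.

Let $B$ be the smallest absolutely convex set which contains the letters and the elements $k!\,x^k$ $(k\ge0)$, and is stable under products and under every $\partial_i$. Its gauge $\|\cdot\|$ is a submultiplicative seminorm on $\GP$ for which the $\partial_i$ are contractions. For $0<\eps\le1$, let $B_\eps$ be the absolutely convex hull of $\bigcup_{l\ge0}(x/\eps)^lB$. These sets have the same stability properties, they grow as $\eps$ decreases, and
\begin{equation}\label{eq:balls}
B\subset B_\eps\subset e^{1/\eps}B.
\end{equation}
An element of $B$ or $B_\eps$ involving only letters from a set $V'\subset V$ belongs to the corresponding ball built on $V'$, as we see by substituting $0$ for the other letters.

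\begin{lem}\label{lem:recursion}
Suppose that each letter has a rank in $\{0,1,\ldots\}$. For each $v\in V$ let $\alpha_v,\beta_v$ be linear combinations of $x$ and letters, and let $q_v\in\GP$ involve only letters of lower rank than $v$. Suppose that $|\alpha_v|,|\beta_v|,\|q_v\|\le C$. Then there is a unique substitution $\Phi$ with $\Phi v=\alpha_v+\beta_v\Phi q_v$ for all $v$, and $|\Phi f|_d\le C'\|f\|$ for all $f$, where $C'$ depends only on $C$ and $d$.
\end{lem}

\begin{proof}
We define $\Phi$ by induction on rank. Let $\rho=\min\{1/d,1/(C+C^2)\}$. The set $\{f:|\Phi f|_{d,\rho}\le1\}$ is absolutely convex, is stable under products and the $\partial_i$, and contains each $k!\,x^k$. If it contains the letters occurring in $q_v$, then $|\Phi q_v|_{d,\rho}\le\|q_v\|$, and so $|\Phi v|_{d,\rho}\le\rho(C+C^2)\le1$. By induction it contains all letters, and hence $B$. We may take $C'=\rho^{-d}$.
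\end{proof}

\begin{lem}\label{lem:inject}
Let $u_h,w_h$ $(h\in H)$ be distinct letters. Let $(Q_h)$ be a bounded family in $\GP$ not involving the letters $u$, and let $\bar Q_h$ be obtained from $Q_h$ by substituting $0$ for all the letters $w$. Suppose that $\{\bar Q_h:h\in H\}$ is separated. Let $\Psi$ be the substitution with $\Psi u_h=Q_hw_h$ which fixes the other letters. If $(g_k)$ is a bounded sequence not involving the letters $w$, and $\Psi g_k\to0$, then $g_k\to0$.
\end{lem}

\begin{proof}
Choose $m$ with $\inf_h|\bar Q_h|_m>0$, and define $\bar\Psi$ like $\Psi$, with $\bar Q_h$ in place of $Q_h$. Let $\GQ$ be the algebra of polynomials involving neither the $u$ nor the $w$. For $h_1,\ldots,h_\ell\in H$, not necessarily distinct, the sums of terms $c\,u_{h_1}^{(\gamma^1)}\cdots u_{h_\ell}^{(\gamma^\ell)}$ with $c\in\GQ$ form a {\em block} of length $\ell$. We claim that, given $d$, $\ell$ and $\eta>0$, there is a $K$ such that
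\begin{equation}\label{eq:block}
|g|_d\le K|\bar\Psi g|_{d+\ell m}+\eta|g|_{d+\ell m}
\end{equation}
for all $g$ in all blocks of length $\ell$.

Otherwise there is a sequence of elements $g$, in blocks whose indices $h_i$ vary along the sequence, with $|g|_{d+\ell m}=1$, $|g|_d\ge\eta$ and $|\bar\Psi g|_{d+\ell m}\to0$. Passing to a subsequence, we find $d'\le d$ such that the components of $g$ of degree less than $d'$ tend to $0$, while the component $g^*$ of degree $d'$ has $|g^*|$ bounded below. In the same way we find degrees $m_i\le m$ and components $Q_i^*$ for the $\bar Q_{h_i}$. The component of $\bar\Psi g$ of degree $d'+\sum m_i$ then differs by $o(1)$ from the polynomial $P$ obtained from $g^*$ by the replacements
\[
\prod_iu_{h_i}^{(\gamma^i)}\longmapsto\prod_i\partial^{\gamma^i}(Q_i^*w_{h_i}).
\]
Hence $|P|\to0$.

Call $\sum|\gamma^i|$ the weight of a term $c\prod u_{h_i}^{(\gamma^i)}$ or $c\prod w_{h_i}^{(\gamma^i)}$; in $g^*$ it is at most $d'$. By Leibniz's rule the product on the right above is $Q_1^*\cdots Q_\ell^*\prod w_{h_i}^{(\gamma^i)}$ plus terms of smaller weight. Let $j$ be the largest weight for which the corresponding part $g^{**}$ of $g^*$ does not tend to $0$. The part of $P$ of weight $j$ is $Q_1^*\cdots Q_\ell^*g^{**}+o(1)$, with $w$ written for $u$ in $g^{**}$. By Theorem~\ref{thm:enflo} this does not tend to $0$, a contradiction.

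Distinct blocks have no monomials in common, and neither do their images under $\bar\Psi$. So \eqref{eq:block} also holds for sums of elements of blocks of length $\ell$.

Now let $g_k^{[\ell]}$ be the part of $g_k$ with exactly $\ell$ factors $u_h^{(\gamma)}$, and suppose inductively that $g_k^{[l]}\to0$ for $l<\ell$. Since $\Psi$ is continuous, the part of $\Psi g_k$ with exactly $\ell$ factors $w_h^{(\gamma)}$ is $\bar\Psi g_k^{[\ell]}+o(1)$. Thus $\bar\Psi g_k^{[\ell]}\to0$, and \eqref{eq:block}, with $\eta$ arbitrary, gives $g_k^{[\ell]}\to0$. As only the parts with $\ell\le d$ contribute to $|g_k|_d$, we conclude that $g_k\to0$.
\end{proof}

\subsection{A radical algebra with many derivations}

\begin{thm}\label{thm:algebra}
There is a separable radical Banach algebra $R\ne\{0\}$, which is an integral domain, such that $\overline{aR}=R$ for all nonzero $a\in R$, and which has an infinite sequence of bounded derivations that are linearly independent over $R$.
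\end{thm}

\begin{proof}
1) {\em The letters.} A polynomial is {\em rational} if its coefficients lie in ${\mathbb Q}(i)$. Fix a sequence $(\eps_n)_{n\ge1}$ in $\{1,\frac12,\frac13,\ldots\}$ taking each value infinitely often. We start with letters $t_1,t_2,\ldots$ of rank $0$. At stage $k\ge1$, for each $n\le k$ and each rational $h\in B_{\eps_n}$ in the letters of earlier stages, we introduce two letters $y_{n,h}$ and $z_{n,h}$ of rank $k$, unless they are already present. We call $n$ their {\em index}; it does not exceed their rank. In the end $h$ runs through the set $H_n$ of all rational elements of $B_{\eps_n}$.

Choose rational polynomials $c_n$, involving only letters of rank less than $n$, so that every pair $(c,1/m)$ with $c$ rational occurs infinitely often as $(c_n,\eps_n)$.

\medskip
2) {\em The relations.} We shall choose inductively $a_n\in\{c_n,1\}$, $r_n>0$ and $M_n\ge1$, and put
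\[
q_{n,h}=a_n+r_nh,\qquad e_{n,h}=M_nq_{n,h}y_{n,h}-x-\eps_nz_{n,h}\qquad(h\in H_n).
\]
A substitution is {\em $n$-admissible} if it annihilates all $e_{i,h}$ with $i\le n$. By induction on rank, it is then determined by its values on the letters other than the $z_{i,h}$ with $i\le n$.

For $n\ge0$ let $\pi_n$ be the $n$-admissible substitution which fixes the $t_j$ and the $y_{i,h}$ with $i\le n$, and annihilates the letters of index greater than $n$. By Lemma~\ref{lem:recursion} and \eqref{eq:balls}, it exists and $\pi_n(B)$ is bounded. Define
\[
p_n(f)=\inf\{\delta>0:\ \pi_nf\in\delta\,\overline{\pi_n(B)}\}.
\]
Then $p_n\le\|\cdot\|$ is a submultiplicative seminorm for which the $\partial_i$ are contractions, and $p_n(f)=0$ only if $\pi_nf=0$. For $\delta>0$ we have $p_n(f)>\delta$ if and only if $\pi_n(f+\delta B)$ is separated.

At step $n$ we take $a_n=c_n$ if $p_{n-1}(c_n)>0$, and $a_n=1$ otherwise, and we set
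\[
r_n=\tfrac12e^{-1/\eps_n}p_{n-1}(a_n).
\]
The next two steps prove the following claim: {\em if $p_{n-1}(f)>\delta>0$, then $p_n(f)>\delta$ for all sufficiently large $M_n$.}

\medskip
3) {\em Non-degeneracy.} Write $y_h,z_h,q_h,\eps$ for $y_{n,h},z_{n,h},q_{n,h},\eps_n$. For $s\in\CC$ with $|s|\le1$, define $(n-1)$-admissible substitutions $\Lambda_s$ and $\Theta$ as follows. They fix the $t_j$ and the $y_{i,h}$ with $i<n$, they annihilate the letters of index greater than $n$, and
\[
\Lambda_sy_h=sy_h,\quad\Lambda_sz_h=\frac{(\Lambda_sq_h)y_h-x}\eps,\qquad\Theta y_h=0,\quad\Theta z_h=\frac{z_h-x}\eps.
\]
By Lemma~\ref{lem:recursion} they exist and are bounded on $B$, uniformly in $s$. We wish to apply Lemma~\ref{lem:inject} with $u_h=z_h$, $w_h=y_h$ and $Q_h=\Lambda_0q_h$, and must check that $\{\bar Q_h\}$ is separated.

Define a substitution $\sigma$ by induction on rank. It fixes the letters of rank less than $n$, and on the others
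\[
(\sigma y_{i,h},\sigma z_{i,h})=
\begin{cases}
(y_{i,\sigma h},\,z_{i,\sigma h})&\hbox{if $i<n$ and $\eps_i\le\eps$,}\\
(0,\,-x/\eps_i)&\hbox{if $i=n$, or if $i<n$ and $\eps_i>\eps$,}\\
(0,\,0)&\hbox{if $i>n$.}
\end{cases}
\]
All these values are rational elements of $B_\eps$. Hence $\sigma h\in H_i$ whenever $h\in H_i$ and $\eps_i\le\eps$, so the first line makes sense. Since $\sigma$ fixes $a_1,\ldots,a_n$, for $i<n$ it maps $e_{i,h}$ to $e_{i,\sigma h}$ or to $0$. Thus $\pi_{n-1}\sigma$ is $(n-1)$-admissible.

Let $\tau$ be the substitution which agrees with $\sigma$ on all the letters $y_{i,h}$ and fixes the others. It does not increase any $|\cdot|_d$, and $\tau y_h=0$. The $(n-1)$-admissible substitutions $\tau\Lambda_0$ and $\pi_{n-1}\sigma$ agree on the letters which determine them, so
\[
\tau\bar Q_h=\tau\Lambda_0q_h=\pi_{n-1}(a_n+r_n\sigma h)\in\pi_{n-1}\big(a_n+\tfrac12p_{n-1}(a_n)B\big),
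\]
by \eqref{eq:balls}. The last set is separated, and therefore so is $\{\bar Q_h\}$.

\medskip
4) {\em Proof of the claim.} Let $\Psi$ be as in Lemma~\ref{lem:inject}, and let $\Xi$ be the continuous substitution which sends each $z_h$ to $x$ and fixes the other letters. Comparing admissible substitutions again, we have $\Lambda_0=\Psi\Theta$ and $\pi_{n-1}=\Xi\Theta$. If $g_k\in f+\delta B$ and $\Lambda_0g_k\to0$, then $\Theta g_k\to0$ by Lemma~\ref{lem:inject}, and so $\pi_{n-1}g_k\to0$, which is impossible. Hence $\Lambda_0(f+\delta B)$ is separated.

For each $g$, the element $\Lambda_sg$ depends polynomially on $s$. By Schwarz's lemma, $|\Lambda_sg-\Lambda_0g|_d\le C_d|s|\,\|g\|$ with $C_d$ independent of $g$ and $s$. So $\Lambda_s(f+\delta B)$ is separated for all small $s$. Finally, $\pi_n$ is $\Lambda_{1/M_n}$ followed by the substitution $y_h\mapsto M_ny_h$, which does not decrease any $|\cdot|_d$. This proves the claim.

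We now choose $M_n$ so that $p_n(f)\ge(1-2^{-n})p_{n-1}(f)$ for the first $n$ terms $f$ of a fixed enumeration of the rational polynomials.

\medskip
5) {\em The algebra.} For rational $f$ the sequence $p_n(f)/\prod_{i=1}^n(1-2^{-i})$ is bounded and eventually non-decreasing. So $p(f)=\lim p_n(f)$ exists, and $p(f)>0$ if $f$ is a nonzero rational polynomial in $x$ and the $t_j^{(\gamma)}$, since then $\pi_nf=f$ for all $n$. By density, $p=\lim p_n$ exists on the completion $\widehat\GP$ of $(\GP,\|\cdot\|)$. Its kernel is a closed ideal, invariant under the $\partial_i$, which contains every $e_{n,h}$. Let $A=\widehat\GP/\ker p$, with the quotient norm.

Let $q\in\widehat\GP$ with $p(q)>0$, and let $\eps=1/m$. Choose a rational $c$ with $\|q-c\|<\frac14e^{-1/\eps}p(c)$, and then $n$ with $(c_n,\eps_n)=(c,\eps)$ and $p_{n-1}(c)>p(c)/2$. Then $a_n=c$ and $\|q-a_n\|<r_n$, so $\|q-q_{n,h}\|<\eps/M_n$ for some rational $h\in B\subset B_\eps$. In $A$ we have
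\[
M_nqy_{n,h}-x=\eps z_{n,h}+M_n(q-q_{n,h})y_{n,h},
\]
which has norm at most $2\eps$. Thus $x\in\overline{qA}$ for every nonzero $q\in A$.

It follows that $0\ne x^2\in\overline{qq'A}$ whenever $q,q'\ne0$, so $A$ is an integral domain. The ideal $R=\overline{xA}$ is radical, because $\|x^k\|\le1/k!$. If $0\ne a\in R$, then $\overline{aR}$ is a nonzero closed ideal of $A$, so it contains $x$ and equals $R$. The $\partial_i$ leave $R$ invariant. They are linearly independent over $R$, since $\det(\partial_i(xt_j))_{i,j\le k}$ is nonzero in $A$ for every $k$.
\end{proof}

\subsection{Discontinuous derivations and automorphisms}

Let $R$ be as in Theorem~\ref{thm:algebra}. Its bounded derivations form a Banach $R$-module $\fd$. Its bounded automorphisms form a topological group $G$, complete for the metric $\|g-h\|+\|g^{-1}-h^{-1}\|$. For a finite set $S\subset R$, let $\fd_S$ consist of the elements of $\fd$ vanishing on $S$, let $\fg_S$ be the closed linear span of $R\fd_S$, and let $G_S$ be the closed subgroup of $G$ generated by $\exp\fg_S$.

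These objects decrease as $S$ increases, $G_S$ fixes $S$ pointwise, and $g\fg_Sg^{-1}=\fg_{g(S)}$ for $g\in G$. Linear algebra over the field of fractions of $R$ shows that $\fd_S\ne\{0\}$, so $\fg_S\ne\{0\}$. For nonzero $a\in R$ the subspace $a\fg_S$ is dense in $\fg_S$, since $aR$ is dense in $R$. If $s\mapsto D_s\in\fg_S$ is piecewise continuous, then the solution of $\dot g_s=D_sg_s$, $g_0=I$, lies in $G_S$, being a limit of products of exponentials.

\begin{lem}\label{lem:dense}
Let $S\subset S'$ be finite subsets of $R$, and let $\xi\in R$ satisfy $\fd_{S'}\xi\ne\{0\}$. Then $\fg_{S'}+\fg_{S\cup\{\xi\}}$ is dense in $\fg_S$, and $G_{S'}G_{S\cup\{\xi\}}$ is dense in $G_S$.
\end{lem}

\begin{proof}
Choose $\Delta\in\fd_{S'}$ with $a=\Delta\xi\ne0$. For $D\in\fd_S$ and $c\in R$ we have
\[
acD=c(D\xi)\Delta+c\big(aD-(D\xi)\Delta\big)\in\fg_{S'}+\fg_{S\cup\{\xi\}},
\]
which proves the first assertion.

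For the second it suffices to factorize $g=\exp(a^2D^m)\cdots\exp(a^2D^1)$, where $D^1,\ldots,D^m\in\fg_S$. We have $g=g_m$, where $g_0=I$ and $\dot g_s=a^2D_sg_s$ with $D_s\in\fg_S$ piecewise constant. The path $\xi_s=g_s\xi$ has the form $\xi+a^2c_s$ with $c_s\in R$ continuous. Hence $\Delta\xi_s=au_s$, where $u_s=1+2c_s\Delta a+a\Delta c_s$ is invertible in $R^\#$. Put
\[
\Delta_s=au_s^{-1}(D_s\xi_s)\Delta\in\fg_{S'},
\]
and let $h_s\in G_{S'}$ solve $\dot h_s=\Delta_sh_s$, $h_0=I$. Since $\Delta_s\xi_s=a^2D_s\xi_s=\dot\xi_s$, uniqueness of solutions gives $h_s\xi=\xi_s$. Moreover
\[
a^2D_s-\Delta_s=a\big(aD_s-u_s^{-1}(D_s\xi_s)\Delta\big)\in\fg_{S\cup\{\xi_s\}}.
\]
So $k_s=h_s^{-1}g_s$ satisfies $\dot k_s=D_s'k_s$ with $D_s'=h_s^{-1}(a^2D_s-\Delta_s)h_s\in\fg_{S\cup\{\xi\}}$. Thus $g=h_mk_m\in G_{S'}G_{S\cup\{\xi\}}$.
\end{proof}

A {\em thread} on a set $Z\subset R$ is a family of cosets $C_S=g_SG_S$ in $G$, indexed by the finite subsets of $Z$, with $C_{S'}\subset C_S$ for $S\subset S'$. If $Z$ is the increasing union of finite sets $S_k$, then any sequence with $g_{k+1}\in g_kG_{S_k}$ defines a thread, by $C_S=g_kG_S$ for $S\subset S_k$. We make the same definitions for the additive group $\fd$ and its subgroups $\fg_S$. The next lemma and its proof, an argument of Mittag-Leffler type (compare \cite{esterle84}), apply to both cases.

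\begin{lem}\label{lem:extend}
A thread on a countable set $Z$ extends to $Z\cup\{\xi\}$, for every $\xi\in R$.
\end{lem}

\begin{proof}
Let $Z$ be the increasing union of finite sets $S_k$, and write $C_k=C_{S_k}$ and $N_k=G_{S_k\cup\{\xi\}}$. We need $g_k\in C_k$ such that $g_k^{-1}g_{k+1}\in N_k$ for all large $k$. If $\fd_{S_k}\xi=\{0\}$ for some $k$, then $N_l=G_{S_l}$ for $l\ge k$, and any choice will do.

Otherwise $C_{k+1}N_k$ is dense in $C_k$ for every $k$, by Lemma~\ref{lem:dense}. Suppose that we have $g_j\in C_j$ for $j\le k$, with $g_j^{-1}g_{j+1}\in N_j$ for $j<k$. Choose $g_{k+1}'\in C_{k+1}$ and $g_k'\in g_{k+1}'N_k$ with $g_k'$ close to $g_k$, and put $g_j'=g_k'g_k^{-1}g_j$ for $j<k$. Since $g_k^{-1}g_j\in G_{S_j}$, the elements $g_1',\ldots,g_{k+1}'$ satisfy the same conditions with $k+1$ in place of $k$. We can arrange that $g_j'$ is within $2^{-k}$ of $g_j$ for all $j\le k$. On repeating this step, each entry converges. The limits have the required properties, because the sets $C_j$ and $N_j$ are closed.
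\end{proof}

\begin{thm}\label{thm:CH}
Assume {\rm CH}. The integral domain $R$ has a discontinuous derivation and a discontinuous automorphism.
\end{thm}

\begin{proof}
A thread on $Z$ defines a map $\theta:Z\to R$, by $\theta(\xi)=g_S\xi$ for $\xi\in S$. On each finite set $\theta$ agrees with an automorphism, or with a derivation in the additive case. So if $Z=R$, then $\theta$ is an injective homomorphism, or a derivation.

We first construct a countable thread for which $\theta$ is unbounded on the unit sphere. Let $S_0=\emptyset$ and $g_0=I$. Given $S_{k-1}$ and $g_{k-1}$, choose $D\in\fg_{S_{k-1}}$ and $\xi_k\in R$ with $\|\xi_k\|=1$ and $D\xi_k\ne0$. The entire function $s\mapsto g_{k-1}\exp(sD)\xi_k$ is not constant. By Liouville's theorem there is an $s$ such that $g_k=g_{k-1}\exp(sD)$ satisfies $\|g_k\xi_k\|\ge k$. In the additive case we take $g_0=0$ and $g_k=g_{k-1}+sD$ instead. With $S_k=S_{k-1}\cup\{\xi_k\}$ this gives a thread such that $\|\theta(\xi_k)\|\ge k$ for all $k$.

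By CH we can enumerate $R$ in order type $\omega_1$. We add its elements to $Z$ one at a time by Lemma~\ref{lem:extend}, taking unions at limit stages; $Z$ is countable at every stage before $\omega_1$. For automorphisms, the cosets $C_S^{-1}=g_S^{-1}G_{\theta(S)}$ form a thread on $\theta(Z)$ which defines $\theta^{-1}$. Applying the lemma to this thread as well, we add each element to $\theta(Z)$. The resulting homomorphism is then surjective.
\end{proof}

\begin{cor}\label{cor:indep}
If {\rm ZFC} is consistent, then each of {\rm (A)}, {\rm (B)} and {\rm (C)} is independent of {\rm ZFC}. The same is true of their restrictions to separable integral domains.
\end{cor}

\begin{proof}
All three hold under (S), by Theorem~\ref{thm:main}. Under CH all three fail for $R$, by Theorem~\ref{thm:CH}; for (B), note that a discontinuous automorphism $\theta$ gives the inequivalent complete algebra norm $a\mapsto\|\theta(a)\|$. Each of (S) and CH is consistent with ZFC.
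\end{proof}

\begin{rem}
Commutativity is essential to the proof of Lemma~\ref{lem:calculus}, where $\lambda^n-\mu^n$ is divided by $\lambda-\mu$. We do not know whether the non-commutative versions of {\rm (A)}, {\rm (B)} and {\rm (C)} are consistent, or whether {\rm (S)} can be replaced in Theorem~\ref{thm:main} by the proper forcing axiom.
\end{rem}

\begin{thebibliography}{99}

\bibitem{allan} G.R. Allan, Embedding the algebra of formal power series in a Banach algebra. {\em Proc. London Math. Soc.} (3) 25 (1972), 329--340.

\bibitem{BBEM} B. Beauzamy, E. Bombieri, P. Enflo and H.L. Montgomery, Products of polynomials in many variables. {\em J. Number Theory} 36 (1990), 219--245.

\bibitem{CEP1} I. Chalendar, J. Esterle and J.R. Partington, Lower estimates near the origin for functional calculus on operator semigroups. arXiv:1504.02383.

\bibitem{CEP2} I. Chalendar, J. Esterle and J.R. Partington, Estimates near the origin for functional calculus on analytic semigroups. arXiv:1709.06777.

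\bibitem{cusack} J. Cusack, Automatic continuity and topologically simple radical Banach algebras. {\em J. London Math. Soc.} (2) 16 (1977), 493--500.

\bibitem{dales} H.G. Dales, {\em Banach algebras and automatic continuity}. Oxford University Press, 2000.

\bibitem{DW} H.G. Dales and W.H. Woodin, {\em An introduction to independence for analysts}. Cambridge University Press, 1987.

\bibitem{enflo} P. Enflo, On the invariant subspace problem for Banach spaces. {\em Acta Math.} 158 (1987), 213--313.

\bibitem{esterle83} J. Esterle, Quasimultipliers, representations of $H^\infty$, and the closed ideal problem for commutative Banach algebras. In {\em Radical Banach algebras and automatic continuity}, Lecture Notes in Math. 975, Springer, 1983, 66--162.

\bibitem{esterle84} J. Esterle, Mittag-Leffler methods in the theory of Banach algebras and a new approach to Michael's problem. {\em Contemp. Math.} 32 (1984), 107--129.

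\bibitem{esterle19} J. Esterle, A holomorphic functional calculus for finite families of commuting semigroups. arXiv:1901.00293.

\bibitem{garimella} R. Garimella, Non-maximal closed prime ideals in a unital commutative Banach algebra are accessible. arXiv:2505.04849.

\bibitem{grabiner} S. Grabiner, The nilpotency of Banach nil algebras. {\em Proc. Amer. Math. Soc.} 21 (1969), 510.

\bibitem{jewell} N.P. Jewell, Continuity of module and higher derivations. {\em Pacific J. Math.} 68 (1977), 91--98.

\bibitem{johnson} B.E. Johnson, Continuity of derivations on commutative algebras. {\em Amer. J. Math.} 91 (1969), 1--10.

\bibitem{kechris} A.S. Kechris, {\em Classical descriptive set theory}. Springer, 1995.

\bibitem{runde} V. Runde, Automatic continuity of derivations and epimorphisms. {\em Pacific J. Math.} 147 (1991), 365--374.

\bibitem{shelah} S. Shelah, Possibly every real function is continuous on a non-meagre set. {\em Publ. Inst. Math. (Beograd) (N.S.)} 57(71) (1995), 47--60; arXiv:math/9511220.

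\bibitem{sinclair} A.M. Sinclair, {\em Automatic continuity of linear operators}. Cambridge University Press, 1976.

\bibitem{thomas} M.P. Thomas, The image of a derivation is contained in the radical. {\em Ann. of Math.} (2) 128 (1988), 435--460.

\end{thebibliography}

\end{document}
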